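\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{example}{Example}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Sol}{\mathbb S}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Ab}{\mathcal A}
\newcommand{\HGM}{\mathcal H}
\newcommand{\bM}{\mathbf M}
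\newcommand{\bC}{\mathbf C}
\newcommand{\ba}{\boldsymbol\alpha}
\newcommand{\bb}{\boldsymbol\beta}

\begin{document}

\title{On the independence of the fibres of rank $2$ hypergeometric motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a rank $2$ hypergeometric motive whose local monodromies have distinct large prime orders in $\mathrm{PGL}_2$ (one of them may be unipotent instead). We prove that the joint Galois image of any $m$ distinct algebraic fibres has Zariski closure containing $\SL_2^m$. In particular no two fibres are isogenous. We deduce that the values of the corresponding Gauss function at all algebraic points other than $0$ and $1$ are linearly independent over $\Qb$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the theorem of Lindemann and Weierstrass, the values of the exponential series at distinct algebraic points are linearly independent over $\Qb$. The situation is less clear for Gauss's series
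\[
{}_2F_1(a,b;c\,|\,z)=\sum_{n\ge0}\frac{(a)_n(b)_n}{(c)_n\,n!}z^n,\qquad a,b,c\in\Q,
\]
which can take algebraic values at infinitely many algebraic points without being an algebraic function (see \cite{BW}). Wolfart \cite{Wo} traced this phenomenon to geometry. Up to a Beta value, the series is a period of Euler's curve, and by W\"ustholz's theorem \cite{Wu} linear relations between such periods come from homomorphisms between Jacobians.

The arithmetic counterpart of the series is the hypergeometric motive $\HGM((a,b),(c,d)|z)$, whose basic properties were established by Golfieri Madriaga, Pacetti and Rodriguez-Villegas in \cite{GPRV}. They show that its specializations are irreducible outside a thin set, ask whether the exceptions are finite in number, and pose the problem of proving large image results. Their motivation is Darmon's program \cite{Da,GP}, where one has to tell the fibre attached to a solution of a generalized Fermat equation from the fibres attached to trivial solutions. Both subjects thus lead to the same question: which relations hold among the algebraic fibres of a hypergeometric motive? We show that for monodromies of distinct large prime orders there are none.

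Let $N$ be the least common denominator of $a-d,b-d,c-d$, and let $F=\Q(\zeta_N)$. For $\xi\ne0,1$ let $\Ab_\xi$ be the new part of the Jacobian of Euler's curve (see \S\ref{sec:motives}). It carries an action of $F$, and $H^1(\Ab_\xi,\Q_\ell)$ is the sum over the primes $\lambda\mid\ell$ of $F$ of two-dimensional $F_\lambda$-spaces $V_\lambda(\xi)$. Up to a twist by a character, these are the realizations of $\HGM((a,b),(c,d)|\xi)$.

\begin{definition}
The \emph{signature} $(e_0,e_1,e_\infty)$ of $(a,b),(c,d)$ consists of the denominators of $c-d$, $a+b-c-d$ and $a-b$, a denominator $1$ being replaced by $\infty$. It is \emph{$C$-admissible} if its entries are distinct and each of them is either $\infty$ or a prime larger than $C$.
\end{definition}

The entries of the signature are the orders in $\mathrm{PGL}_2$ of the three local monodromies.

\begin{thmA}\label{thm:A}
There is an absolute constant $C$ with the following property. Suppose that the signature is $C$-admissible. Let $L\supseteq F$ be a number field and let $\xi_1,\dots,\xi_m\in L\setminus\{0,1\}$ be distinct. Then for every prime $\lambda$ of $F$, the Zariski closure of the image of $\Gal_L$ in $\prod_i\GL(V_\lambda(\xi_i))$ contains $\SL_2^m$.
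\end{thmA}

So no specialization is reducible or has complex multiplication, which answers the question of \cite{GPRV} for these signatures. Moreover the Galois representation determines $\xi$, even after twisting and after restriction to an open subgroup. The reason turns out to be local.

\begin{thmA}\label{thm:B}
For each prime $p>100$ there is a constant $C(p)$ with the following property. Suppose that the signature is $C(p)$-admissible, and let $t,t'\in\Qb_p\setminus\{0,1\}$.
\begin{enumerate}
\item The commutant of $F$ in $\End(\Ab_t)\otimes\Q$ is $F$.
\item Suppose that over some finite extension of $\Q_p$ the representation $V_\lambda(t')$ is a twist of $V_\lambda(t)$ by a character, for every $\lambda\mid p$. Then $t=t'$.
\end{enumerate}
\end{thmA}

Together with W\"ustholz's theorem, this gives an analogue for Gauss's function of the theorem of Lindemann and Weierstrass.

\begin{thmA}\label{thm:C}
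Let $a,b,c\in\Q$, with $c\notin\Z_{\le0}$, be such that $(a,b),(c,1)$ has $C$-admissible signature, and let $f(z)={}_2F_1(a,b;c\,|\,z)$. Let $\xi_1,\dots,\xi_m$ be distinct algebraic numbers different from $0$ and $1$, and choose a branch of $f$ at each of them. Then the numbers
\[
1,\ f(\xi_1),\ f'(\xi_1),\ \dots,\ f(\xi_m),\ f'(\xi_m)
\]
are linearly independent over $\Qb$.
\end{thmA}

\begin{example}
Let $q\neq r$ be primes larger than $C$. The Frey motives for the equation $x^q+y^r=z^n$ have parameters $(\frac1r,-\frac1r),(\frac1q,-\frac1q)$ and $(\frac1{2r},-\frac1{2r}),(\frac1q,-\frac1q)$ (see \cite{GP}, and \cite{MPV} for their modularity). Their signature is $(q,\infty,r)$, so Theorem~\ref{thm:A} applies. Theorem~\ref{thm:C} applies for instance to ${}_2F_1(\frac1q+\frac1r,\frac1q-\frac1r;1\,|\,z)$.
\end{example}

\begin{example}
Some hypothesis on the signature is needed. Legendre's family, of signature $(\infty,\infty,\infty)$, has infinitely many pairs of isogenous fibres. The equation of ${}_2F_1(\frac1r,1-\frac1r;1\,|\,z)$, of signature $(\infty,\infty,r)$, is invariant under $z\mapsto1-z$ however large $r$ is.
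\end{example}

Let us compare with earlier work. For non-arithmetic monodromy, the set of algebraic points where Gauss's function is algebraic is finite, by Wolfart \cite{Wo}, Cohen and W\"ustholz \cite{CW}, and Edixhoven and Yafaev \cite{EY}. By Orr \cite{Or}, a curve in the moduli space of abelian varieties which is not weakly special meets each isogeny class in a finite set. These results concern one isogeny class at a time, and they leave a finite set undetermined. Pairs of isogenous fibres, with both members varying, belong to the Zilber--Pink conjecture for the square of the base, and we know of no earlier proof that they are even finite in number in our families. Linear independence at several points was proved with Pad\'e approximants by David, Hirata-Kohno and Kawashima \cite{DHK}, for points which are very close to the origin in terms of their height. Theorem~\ref{thm:C} restricts the parameters but not the points.

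The proof of Theorem~\ref{thm:B} uses a single invariant, the cross-ratio of four Frobenius translates of Hodge lines. There is one such number for each conjugate of the parameters. The conjugates equidistribute, so we can prescribe their digits in base $p$. Changing one digit replaces a Hodge line by a contiguous one, and contiguous lines determine $t$. This settles the case of points of bounded ramification. Most of the work concerns points near the boundary of their residue disc, where the invariant is governed by digits arbitrarily far along the expansion.

Several ingredients come from elsewhere. Comparing the Hodge filtration with Frobenius to constrain the fibres of a family goes back to Dwork and Ogus \cite{DO} and de Jong and Noot \cite{dJN}, and it underlies \cite{LV}. Our invariant is a relative of Buium's isogeny covariant differential modular forms \cite{Bu}. The Frobenius structure and its continuity in the parameters are due to Dwork \cite{Dw1,Dw2}. Equidistribution of conjugate parameters was used by McMullen \cite{Mc} for triangle groups, and contiguity by Beukers and Forsg\aa rd \cite{BF} for special values.

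\medskip

The plan of the article is the following. In \S\ref{sec:motives} we normalize the parameters, and in \S\ref{sec:frob} we describe the Frobenius structure and the invariant. Section~\ref{sec:limits} sets up a passage to the limit along a sequence of counterexamples. Sections~\ref{sec:inner} and~\ref{sec:outer} study points away from and near the boundary of a residue disc. Theorem~\ref{thm:B} is proved in \S\ref{sec:local}, and Theorems~\ref{thm:A} and~\ref{thm:C} in \S\ref{sec:global}.

The following problems are not solved here.
\begin{itemize}
\item Find an explicit value of $C$. Our argument is by compactness.
\item Treat composite signatures, and motives of higher rank.
\item Prove a version of Theorem~\ref{thm:A} modulo $\lambda$ which is uniform in the fibres. This is what Darmon's program ultimately requires.
\end{itemize}

\section{Rank two hypergeometric motives}\label{sec:motives}

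From now on the signature is $C$-admissible for some $C\ge2$. Let $\mu=(\mu_1,\dots,\mu_4)$ be the vector of fractional parts of $(d-b,\,b-c,\,a-d,\,c-a)$. Euler's curve is
\[
y^N=x^{N\mu_1}(1-x)^{N\mu_2}(1-tx)^{N\mu_3}.
\]
It is branched over $0,1,1/t,\infty$ with exponents $\mu_1,\dots,\mu_4$. The variety $\Ab_t$ is the part of its Jacobian on which $y\mapsto\zeta_Ny$ acts through primitive $N$-th roots of unity. We will not need the original parameters again until \S\ref{sec:global}, and we reuse their letters.

A permutation of the branch points identifies the curve, over an algebraic closure, with an Euler curve whose exponents are permuted and whose parameter is one of $t,1-t,1/t,t/(t-1),\dots$. We may therefore permute the singular points $t=0,1,\infty$, and we assume that $e_1$ and $e_\infty$ are finite. The entries of the signature are the denominators of $\mu_3+\mu_4$, $\mu_2+\mu_3$ and $\mu_1+\mu_3$. Hence
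\begin{equation}\label{eq:mu}
\mu\equiv(\iota-\alpha-\beta+\theta,\ \ \iota+\alpha+\beta+\theta,\ \ \iota+\alpha-\beta-\theta,\ \ \iota-\alpha+\beta-\theta)\pmod{\Z^4},
\end{equation}
where $\iota\in\{0,\frac12\}$, and $\theta,\alpha,\beta\in\Q/\Z$ have orders $e_0,e_1,e_\infty$ (with $\theta=0$ if $e_0=\infty$). Every $\mu_i$ has denominator $N$. The \emph{conjugates} $j\mu$, for $j\in(\Z/N)^\times$, index the eigenspaces of $F$ on $H^1(\Ab_t)$. We represent them in $(0,1)^4$. They are obtained by letting $\theta,\alpha,\beta$ run \emph{independently} over the elements of the given orders.

\begin{lemma}\label{lem:sym}
Let $h\in(\Z/N)^\times=\Gal(F/\Q)$ be congruent to $\pm1$ modulo each finite $e_i$. Composing the action of $F$ with $h$ changes the Galois representation $H^1(\Ab_t,\Q_p)$ only by a character with values in $(F\otimes\Q_p)^\times$.
\end{lemma}

\begin{proof}
After a Kummer twist, the three local monodromies lie in $\SL_2(F)$, and their traces have the form $\pm(\zeta+\zeta^{-1})$ with $\zeta$ of order $1$ or $e_i$. These traces are fixed by $h$, and they determine the absolutely irreducible monodromy representation. So the two geometric local systems differ by a Kummer twist. By Schur's lemma the arithmetic ones differ by a further constant character.
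\end{proof}

\section{The Frobenius structure}\label{sec:frob}

Fix a prime $p>100$ not dividing $N$, and normalize the valuation of $\Cp$ by $v(p)=1$. In $p$-adic formulas $O(p^c)$ denotes an element of valuation at least $c$. Let $W=W(\overline\FF_p)$ and $K_0=W[1/p]$, and let $S$ be the $p$-adic completion of $\Z_p[t,1/t(1-t)]$.

On the residue disc of $1$ we use the coordinate $T=1-t$ and the Frobenius lift $\phi(t)=1-(1-t)^p$. On the other discs we use $\phi(t)=t^p$ and $T=t-\tau$, with $\tau$ the Teichm\"uller centre (and $T=1/t$ at $\infty$).

\subsection{Frobenius matrices}
Let $\mu\in\Z_p^4$ have sum $|\mu|\in\{1,2,3\}$, and let $f_\mu$ be the symbol $x^{\mu_1}(1-x)^{\mu_2}(1-tx)^{\mu_3}$. The line bundle $\mathcal L_\mu=\mathcal O(-|\mu|\infty)f_\mu$ on $\mathbb P^1_S$ has a logarithmic connection with residues $\mu_i$. Its first logarithmic de Rham cohomology $H(\mu)$ is an extension of $H^1(\mathcal O(-|\mu|))$ by $\Fil=H^0(\mathcal O(2-|\mu|))$. It has rank two and carries the Gauss--Manin derivative $\nabla=\nabla_{d/dt}$.

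We call $\mu$ \emph{hyperbolic} if $|\mu|=2$. In that case $\Fil$ is spanned by
\[
\omega=\frac{f_\mu\,dx}{x(1-x)(1-tx)},
\]
which satisfies the differential equation of ${}_2F_1(\mu_1,1-\mu_3;\mu_1+\mu_2\,|\,t)$. The class of $\nabla\omega$ modulo $\Fil$ is the product of $\omega$ with the Kodaira--Spencer class of the four points. So it equals the \v Cech class $x^{-1}f_\mu$ times a unit independent of $\mu$, and $\omega,\nabla\omega$ is a basis of $H(\mu)$.

Suppose that $p\mu'-\mu\in\{0,\dots,p-1\}^4$, so that $f_{\mu'}^p/f_\mu$ is a polynomial. For a local logarithmic Frobenius lift $\tilde\phi$ on $\mathbb P^1_S$, the quotient $\tilde\phi^*f_{\mu'}/f_{\mu'}^p$ is a product of binomial series $(1+p\,*)^{\mu_i'}$. This defines a morphism of logarithmic crystals from the pullback of $\mathcal L_{\mu'}$ to $\mathcal L_\mu$, and hence a horizontal map
\[
\Phi\colon\phi^*H(\mu')\to H(\mu).
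\]
By construction $\Phi$ is \emph{continuous in the parameters}: modulo $p^l$ it depends only on $p\mu'-\mu$ and on $\mu'$ modulo $p^l$.

For $\mu\in(0,1)^4$ rational, the $\mathcal L_\mu$ are the eigensheaves of the cyclic cover \cite[\S3]{EV}. Thus $H(\mu)$ is an eigenspace in the cohomology of Euler's curve and $\Phi$ is its crystalline Frobenius. For such a $\mu$ and $k\in\Z$, let $\mu^{(k)}$ be the conjugate $p^{-k}\mu$. We call $k$ a \emph{position}, and say that it is hyperbolic if $\mu^{(k)}$ is.

\begin{lemma}\label{lem:matrix}
Let $k<k'$ be successive hyperbolic positions. After division by a power of $p$, the iterated Frobenius from position $k'$ to position $k$ is given by
\[
\omega\mapsto p(m_1\omega+m_2\nabla\omega),\qquad\nabla\omega\mapsto m_3\omega+m_4\nabla\omega,
\]
where $m_i\in S$ and $\Delta=m_1m_4-m_2m_3$ is a unit. There is an integer $c$, depending only on $p$, with the following properties.
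\begin{enumerate}
\item On each residue disc, with its chosen lift, $m_i\in T^{-cp^{k'-k}}W[[T]]$.
\item The reductions of $m_4$ and $\Delta$ modulo $p$ are independent of the lift. They are non-zero rational functions of degree at most $cp^{k'-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By strong divisibility \cite{Ma}, $\Phi$ maps $\phi^*(H(\mu')+p^{-1}\Fil)$ onto $H(\mu)$. If $\mu'$ is not hyperbolic, this says that $\Phi$ or $\Phi/p$ is an isomorphism. The shape of the matrix follows.

Only the singular discs matter in (1). There the family of curves becomes semistable over $W[[T^{1/N}]]$, since $p\nmid N$, so the matrix extends meromorphically to the disc. Being horizontal, it has the form $Y_k(T)\,C\,Y_{k'}(T^{p^{k'-k}})^{-1}$, with $C$ constant and $Y_k,Y_{k'}$ fundamental matrices whose exponents are absolutely bounded. This bounds the order of the pole. The coefficients are integral because $m_i\in S$.

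A change of lift composes the matrix with one congruent to the identity. So the reductions in (2) do not depend on the lift, and (1) bounds their degrees. Finally, the image of the matrix modulo $p$ is a horizontal line. The line spanned by $\omega$ is not horizontal, so $m_4\not\equiv0$.
\end{proof}

Give the line spanned by $\omega+z\nabla\omega$ the coordinate $z$. The inverse of Frobenius sends the line $z$ at the point $t$ to the line
\[
M(t,z)=p\,\frac{m_1z-m_2}{m_4-m_3z}
\]
at the point $\phi^{k'-k}(t)$. We denote by $u,r\in\FF_p(t)$ the reductions of $\Delta/m_4^2$ and $-m_2/m_4$.

\subsection{Digits and contiguity}
Explicit formulas are only needed for the parameters
\[
\mu(a,b)=(1-a,\,a,\,b,\,1-b),\qquad a,b\in\Z_p.
\]
Write $pa'=a+A$ and $pb'=b+B$ with \emph{digits} $A,B\in\{0,\dots,p-1\}$. Lemma~\ref{lem:matrix} holds for the map from $\mu(a',b')$ to $\mu(a,b)$, by continuity and the density of rational parameters. The functions $u$ and $r$ depend only on the digits and on $(a',b')$ modulo $p^2$, so there are finitely many of them. Two pairs of digits are \emph{neighbours} if they differ by $\pm1$ in exactly one entry.

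\begin{lemma}\label{lem:digits}
\begin{enumerate}
\item There is a fixed $u_*\in\FF_p(t)$ such that, up to a factor in $\FF_p^\times$,
\[
u=u_*\,\frac{(1-t)^{A+B}}{h_{A,B}(t)^2},\qquad h_{A,B}(t)=\sum_k\binom Ak\binom Bkt^k.
\]
\item Let $r^+,r^-$ belong to neighbouring pairs of digits and the same $(a',b')$. Then $J=r^+-r^-$ has non-zero derivative.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Modulo $p$, Frobenius sends $x^{-1}f_{\mu'}$ to $x^{-1-A}(1-x)^A(1-tx)^Bf_\mu$. The coefficient of $x^{-1}$ is $\pm h_{A,B}$, so $m_4\equiv\pm h_{A,B}$ up to a fixed unit. The Wronskian of the equation is $t^{-1}(1-t)^{a+b-2}$. Since $\det\Phi$ is horizontal, $\Delta\equiv(1-t)^{A+B}$ up to a constant and a fixed unit.

(2) A horizontal line satisfies $dz/dt\equiv-1$ modulo $z$, and $M$ preserves horizontal lines. At $z=0$ this gives $dr/dt-u\equiv-\phi'(t)/p$. Hence $dJ/dt=u^+-u^-$. By (1), the orders of $u^+$ and $u^-$ at $t=1$ have different parities.
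\end{proof}

Let $a,b\notin\Z$. The bundles attached to $\mu(a,b)$ and $\mu(a+1,b-1)$ both lie in the one with residues $(-a,a,b-1,1-b)$, and the inclusions induce isomorphisms on cohomology after inverting $p$. This identifies the spaces $H(\mu(a+n,b-n))[1/p]$ for $n\in\Z$. The identifications respect $\nabla$, and they respect the maps $\Phi$ coming from a common $\mu'$.

Let $\omega_n$ be $(-1)^n$ times the form $\omega$ of $\mu(a+n,b-n)$, and put $\kappa=a-b$. The classical contiguity relations read
\begin{gather}
a(1-b)\,\omega_1=(1-b)\bigl(a-(\kappa+1)t\bigr)\omega_0+(\kappa+1)\,t(1-t)\nabla\omega_0,\label{eq:cont}\\
X_n\omega_{n+1}+Y_n\omega_{n-1}=(t-Z_n)\,\omega_n,\qquad Z_n=\frac12-\frac{(a+b-1)^2}{2((\kappa+2n)^2-1)}.\label{eq:rec}
\end{gather}
Here $X_0=-\frac{a(1-b)}{\kappa(\kappa+1)}$ and $Y_0=-\frac{b(1-a)}{\kappa(\kappa-1)}$, and $X_n,Y_n$ are obtained by shifting $(a,b)$. For $n\ge1$ let $K_n$ be the coefficient of $t(1-t)\nabla\omega_0$ in $\omega_n$. It is a polynomial in $t$.

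\begin{lemma}\label{lem:K}
Fix a value of $t$ and a value of $a+b$ outside $\Z$. Then $K_n$ is a non-zero rational function of $a$.
\end{lemma}

\begin{proof}
By \eqref{eq:cont}, $K_n$ is regular when $a,b\notin\Z$. Take $\kappa=1-n$. Then $(a+n-1,b-n+1)=(b,a)$, so $\omega_{n-1}=\omega_0$ by the symmetry of Gauss's series and the irreducibility of its equation. Now \eqref{eq:cont} gives $K_n=n/(b(1-a))$.
\end{proof}

\subsection{Local solutions}
We will work on a non-singular disc, on the disc of $1$, and, only when $e_0=\infty$, on the disc of $0$. The equation of $\omega$ has a standard basis of solutions, which we write as a column $y=\bM(T)g(T)$ with $g\in K_0[[T]]^2$. In the three cases,
\[
\bM=1,\qquad\bM=\begin{pmatrix}1&0\\0&T^{\sigma-1}\end{pmatrix}\quad(\sigma=\mu_2+\mu_3),\qquad\bM=\begin{pmatrix}1&0\\\log T&1\end{pmatrix},
\]
where $\log p=0$. In the first case the Wronskian matrix of $y$ is the identity at $T=0$. In the others $g(0)$ is $(1,1)$ and $(1,0)$ respectively.

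We say that $\sigma\in\Z_p$ is \emph{$C_1$-Diophantine} if $|\sigma+l|_p\ge C_1^{-1}(1+|l|)^{-2}$ for all $l\in\Z$. Under this condition the coefficients of $g$ have polynomial growth, uniformly in $\mu$ and in the disc. For non-singular discs this is the bound of Dwork and Robba \cite{DR}. For the others it follows from the explicit hypergeometric series, using $v((x)_i)\ge v(i!)$ and $v((x)_i)\le v(i!)+\max_{l<i}v(x+l)$ for $x\in\Z_p$. Consequently, \emph{on each closed subdisc $g$ and $g'$ are uniformly bounded and uniformly continuous in $\mu$}.

\subsection{An invariant of the Galois representation}
Let $D_\mu(t)$ be the $\mu$-eigenspace of $D_{\rm pst}(H^1(\Ab_t,\Q_p))$, with scalars extended to $K_0$. The semilinear Frobenius $\varphi$ maps $D_{\mu^{(1)}}(t)$ to $D_\mu(t)$. Fix a continuous automorphism $\gamma$ of $\Cp$ inducing Frobenius on $K_0$. For a hyperbolic position $d\ge0$ define the line
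\[
\Lambda_d(\mu,t)=(\varphi\otimes\gamma)^d\,\Fil\bigl(D_{\mu^{(d)}}(t)\otimes\Cp\bigr)\subset D_\mu(t)\otimes\Cp.
\]
For $k\ge d$ put $x_{d,k}=\phi^{k-d}(\gamma^dt)$. The residue disc of this point depends only on $k$. Define $z_{d,k}$ at successive hyperbolic positions by
\[
z_{d,d}=0,\qquad z_{d,k'}=M(x_{d,k},z_{d,k}).
\]

\begin{proposition}\label{prop:inv}
\begin{enumerate}
\item Let $n$ be a hyperbolic position and $y$ the basis of solutions for $\mu^{(n)}$. In a suitable basis of $D_\mu(t)$, each $\Lambda_d$ with $d\le n$ is spanned by $y(x_{d,n})+z_{d,n}\,y'(x_{d,n})$. On the disc of $1$ we fix a root $s=T(t)^{1/N}$ and take $T(x_{d,k})^{1/N}=(\gamma^ds)^{p^{k-d}}$.
\item Let $t,t'$ satisfy the hypothesis of Theorem~\ref{thm:B}(2), and let $h$ be as in Lemma~\ref{lem:sym}. For each conjugate $\mu$ there is a linear isomorphism taking $\Lambda_d(\mu,t)$ to $\Lambda_d(h\mu,t')$ for all $d$.
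\end{enumerate}
\end{proposition}

\begin{proof}
(1) The family of curves is smooth over $W[[T]]$ or semistable over $W[[T^{1/N}]]$. By the semistable comparison theorem \cite{Ts}, $D_{\rm pst}$ of a fibre is its Hyodo--Kato cohomology. This is the fibre at the centre of the relative logarithmic $F$-isocrystal, and the isomorphism with de Rham cohomology is parallel transport (see \cite[\S5]{HK} and \cite{CI}). So $D_\mu(t)$ is the space of horizontal sections of $H(\mu)$, with $T^{1/N}$ or $\log T$ adjoined, and $\varphi$ is induced by $\Phi$. Now $\gamma^d$ carries the Hodge line at $t$ to the Hodge line at $\gamma^dt$. Moving the latter to position $n$ by $\Phi^{-1}$ gives the line $z_{d,n}$ at $x_{d,n}$.

(2) By Lemma~\ref{lem:sym} the two representations differ by a character. It is a summand of their $\mathrm{Hom}$, hence potentially semistable. Tensoring with a filtered $\varphi$-module of rank one does not change the configuration of lines.
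\end{proof}

Write $\Lambda_d'=\Lambda_d(\mu,t')$. If the positions $0,\dots,3$ are hyperbolic, (2) implies
\begin{equation}\label{eq:R}
\det(\Lambda_0\otimes\Lambda_0',\ \Lambda_1\otimes\Lambda_1',\ \Lambda_2\otimes\Lambda_2',\ \Lambda_3\otimes\Lambda_3')=0.
\end{equation}
For distinct lines this is the equality of the two cross-ratios.

\section{Limits of parameters}\label{sec:limits}

If Theorem~\ref{thm:B} fails, there is a sequence of counterexamples in which all finite $e_i$ tend to infinity. We fix such a sequence until the end of \S\ref{sec:local} and omit its index. Limits are taken along a non-principal ultrafilter, and assertions are meant for a set of indices belonging to it. A bounded sequence in $\Cp$ has a limit in the field $\bC$ of bounded sequences modulo those tending to $0$. This is a complete valued field of characteristic zero.

\subsection{Equidistribution}
Embed $\Z_{(p)}/\Z$ diagonally in the solenoid $\Sol=(\RR\times\Z_p)/\Z$, whose character group is $\Z[1/p]$. Let $\theta_k,\alpha_k,\beta_k$ be the parameters \eqref{eq:mu} of $\mu^{(k)}$. A \emph{window} is a position, which may depend on the index.

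\begin{lemma}\label{lem:equi}
Let $n,n'$ be windows. As $\beta$ runs over the elements of order $e_\infty$, the pairs $(\beta_n,\beta_{n'})$ equidistribute in a closed connected subgroup $\Gamma_\beta\subseteq\Sol^2$ whose two projections are surjective and open. Either $\Gamma_\beta=\Sol^2$, or $p^{n-n'}\equiv w\pmod{e_\infty}$ for a fixed $w\in\Q^\times$ and $\Gamma_\beta$ is cut out by the characters $(k,k')$ with $k+wk'=0$. The same holds for $\alpha$ and $e_1$, with a group $\Gamma_\alpha$.
\end{lemma}

\begin{proof}
The average of the character $(k,k')$ is $1$ if $k+p^{n-n'}k'\equiv0\pmod{e_\infty}$, and it tends to $0$ otherwise. Since $e_\infty$ is a prime tending to infinity, the characters of the first kind form a saturated subgroup meeting both axes trivially.
\end{proof}

In the second case $\Gamma_\beta$ contains the real line $\{(s,ws):s\in\RR\}$. If $\Gamma_\beta=\Sol^2$ we put $w=2$, so that this remains true.

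Whenever two windows $n,n'$ are given, possibly equal, we make the following choices.
\begin{itemize}
\item We choose $\theta$ so that $\theta_0,\theta_n,\theta_{n'}\to0$ in $\Sol$. This is possible by the pigeonhole principle.
\item We choose $\alpha$ so that the representatives in $(0,1)$ of $2\alpha_n$ and $2\alpha_{n'}$ are $C_1$-Diophantine for a fixed $C_1$, and so that the limit $(\ba,\ba')$ of $(\alpha_n,\alpha_{n'})$ is \emph{generic}. This means that no non-trivial character of $\Gamma_\alpha$ maps it to a root of unity, and that the base $p$ expansions of the real parts of $2\ba$ and $2\ba'$ contain every finite word.
\end{itemize}
Generic points have full measure. For a given $l$, at most $1+e_1C_1^{-1}(1+|l|)^{-2}$ of the fractions $i/e_1\in(0,1)$ violate the Diophantine inequality, and none does if $1+|l|\ge e_1/C_1$. So the Diophantine condition discards a proportion at most $10/C_1$. Hence $\alpha$ exists, and we may also require $(\ba,\ba')$ to lie in any given set of positive measure.

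After these choices \emph{only $\beta$ varies}, except in Proposition~\ref{prop:opposite}. In particular the exponent $\sigma$ at each position is fixed modulo $\Z$.

\subsection{Walls}
Let $\bb=\lim\beta_n$, and put $a=\iota+\ba+\bb$ and $b=\iota+\ba-\bb$ in $\Sol$. We say that $\bb$ is on a \emph{wall} of $a$ if the real part of $a$ lies in $\Z[1/p]$. The wall has \emph{level} $i<0$ if the denominator is exactly $p^{-i}$. Walls of $b$ are defined likewise. No point is on walls of both kinds, since the real part of $a+b=2\ba$ is irrational.

Off the walls, $a$ has a unique representative
\[
\Bigl(\sum_{k<0}A_kp^k,\ -\sum_{k\ge0}A_kp^k\Bigr)\in(0,1)\times\Z_p,\qquad A_k\in\{0,\dots,p-1\}.
\]
Put $a_k=-\sum_{l\ge0}A_{k+l}p^l$, so that $pa_{k+1}=a_k+A_k$. Define $B_k$ and $b_k$ in the same way. Since $\theta_n\to0$, for each fixed $k$ the position $n+k$ is hyperbolic, and
\[
\mu^{(n+k)}\to\mu(a_k,b_k)\quad\text{in }\Z_p^4.
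\]
The Frobenius matrices near the window thus converge to those with digits $(A_k,B_k)$.

The same remark at the window $0$ shows that the positions $0,\dots,3$ are hyperbolic outside a vanishing proportion of the $\beta$. We discard the exceptions. Every point of $\Gamma_\beta$ is still a limit of the remaining ones.

A \emph{segment} is a set of points $\bb+s$, with $s$ in a real interval, on which the digits with $k\ge0$ are constant. At a wall of level $i$ the digit sequence has two one-sided limits. They agree for $k>i$ and are neighbours at $k=i$.

\begin{definition}
The specialization $t$ is \emph{outer} if $v(T(t))\to0$, and \emph{inner} otherwise.
\end{definition}

In \S\S\ref{sec:inner}--\ref{sec:outer} we assume that the specializations avoid the disc of $\infty$, and also the disc of $0$ if $e_0$ is finite.

\section{Inner specializations}\label{sec:inner}

Let $t$ be inner, and use the window $0$. Choose $\alpha$ so that the digits $D_0,\dots,D_3$ of $2\ba$ are at least $3$. Fix the real part of $a$, off the walls and smaller than that of $2\ba$. Fix also $a_4\in\Z_p$, outside a countable set which we enlarge as needed. For each $\mathbf n\in\{0,1,2,3\}^4$ choose $\beta$ so that $A_d=n_d$ for $0\le d\le3$. No carries occur, so $B_d=D_d-n_d$, and the exponents $\sigma$ at the positions $0,\dots,4$ do not depend on $\mathbf n$.

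In the standard bases of solutions, transport from position $d$ to position $4$ is a constant matrix $C_d$. It is diagonal on the disc of $1$. On the disc of $0$ it conjugates $\bM$ to $\bM^{p^{4-d}}$. Evaluating the Frobenius matrices and the solutions at $T=p$ shows that $C_d$ converges to an invertible matrix. Let $g_d$ be $C_d$ times the vector $g$ of position $d$. Then
\begin{equation}\label{eq:inner}
\Lambda_d=\bigl[\bM_d\,g_d(\gamma^dt)\bigr],
\end{equation}
where $\bM_d\in\GL_2(\Cp)$ may be unbounded but \emph{does not depend on $\mathbf n$}.

The limit of $g_d$ depends only on $n_d,\dots,n_3$. Fix $n_{d+1},\dots,n_3$, and let $g^{[0]},\dots,g^{[3]}$ be the limits for the four values of $n_d$. Since contiguity respects $\Phi$, they satisfy the recurrence \eqref{eq:rec} up to signs. By \eqref{eq:cont}, the determinant of two consecutive ones is a non-zero constant times $t(1-t)$ times the Wronskian, divided by $\det\bM$. So it vanishes nowhere on the disc, not even at the centre. The Diophantine condition gives $a_d+b_d\ne1$, so $Z_1$ and $Z_1+Z_2$ are non-constant functions of $a_4$.

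\begin{lemma}\label{lem:inner}
A non-zero multihomogeneous form over $\bC$, of degree at most $2$ in each of four vector variables, cannot vanish at $(\lim g_d(\gamma^dt))_{0\le d\le3}$ for all $\mathbf n$.
\end{lemma}

\begin{proof}
Take $a_4$ so that $Z_1\ne\lim\gamma^dt$ in all cases. Then $g^{[0]},g^{[1]},g^{[2]}$ are pairwise independent at that point. Vary $n_0$, then $n_1$, and so on.
\end{proof}

\begin{proposition}\label{prop:inner}
If $t\ne t'$ are both inner, then \eqref{eq:R} fails for some conjugate.
\end{proposition}

\begin{proof}
Let $\tilde g_d$ be the vectors \eqref{eq:inner} for $t'$, and put $v_d=g_d(\gamma^dt)\otimes\tilde g_d(\gamma^dt')$. Relation \eqref{eq:R} says that a non-zero linear form independent of $\mathbf n$ kills $v_0\otimes\dots\otimes v_3$. We show that these $4^4$ tensors form a basis.

Let $x,x'$ be the limits of $\gamma^dt,\gamma^dt'$. In the basis $g^{[1]}(x),g^{[2]}(x)$, the vectors $g^{[0]}(x)$ and $g^{[3]}(x)$ are proportional to $(x-Z_1,-X_1)$ and $(-Y_2,x-Z_2)$. Hence the determinant of the four tensors $g^{[n]}(x)\otimes\tilde g^{[n]}(x')$ is a nowhere vanishing factor times
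\[
(x-Z_1)(x-Z_2)-(x'-Z_1)(x'-Z_2)=(x-x')(x+x'-Z_1-Z_2).
\]
We take $a_4$ so that the last factor is never zero. If $x\ne x'$, the four limits of $v_d$ form a basis.

If $x=x'$, then $t$ and $t'$ are in the same disc and $\tilde g_d=g_d$. In this case we divide the antisymmetric coordinate of $v_d$ by $\gamma^d(t-t')$, a change of basis independent of $\mathbf n$. The new coordinate is a divided difference of convergent power series, so it has a limit. The factor $x-x'$ disappears from the determinant, and again the four limits form a basis.

This holds for each $d$ and each choice of $n_{d+1},\dots,n_3$. So the limits of the $4^4$ tensors form a basis, and therefore the tensors themselves do.
\end{proof}

\section{Outer specializations}\label{sec:outer}

Fix $\epsilon>0$, small in terms of $p$. A window $n$ is \emph{adapted} to an outer $t$ if $0<\lim p^nv(T(t))\le\epsilon$. Such windows exist, and they tend to infinity. For $k\le n$ we have $v(T(x_{d,k}))=p^{k-d}v(T(t))$.

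We evaluate an element of $\overline\FF_p(t)$ at these points by lifting its Laurent expansion in $T$ to $W$. We write $X\approx Y$ if $X=Y(1+O(p^{1/20}))$. By Lemma~\ref{lem:matrix} and the choice of $\epsilon$, all values $m_i(x_{d,k})$ met before position $n$ have valuation at least $-10^{-3}$. The values of $m_4$, $u$ and $J$, and their products along successive positions, have valuation between $-10^{-3}$ and $10^{-3}$, because the bounds form a geometric series. Hence $v(z_{d,k})\ge9/10$, and for $x=x_{d,k}$,
\begin{align}
M(x,z)&=p\,r(x)+O(p^{3/2})&&\text{if }v(z)\ge9/10,\label{eq:value}\\
M(x,z)-M(x,\tilde z)&\approx p\,u(x)\,(z-\tilde z)&&\text{if }v(z),v(\tilde z)\ge1/10.\label{eq:contract}
\end{align}
In particular the maps $M$ are contractions. So $z_d=\lim z_{d,n}\in\bC$ depends only on the digit sequence $(A_k,B_k)_{k\in\Z}$ at the window, and it is a continuous function of that sequence.

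\subsection{Jumps}
Consider two digit sequences which agree above $i<0$ and are neighbours at $i$. By \eqref{eq:value}, \eqref{eq:contract} and the congruence $x_{d,k+1}\equiv x_{d,k}^p\pmod p$,
\begin{equation}\label{eq:jump}
z_d^+-z_d^-\approx p^{-i}\,U(x_{d,n+i}),\qquad U=J\prod_{0<k<-i}u_{i+k}^{p^k}.
\end{equation}
Here $u_{i+k}$ belongs to the digits at $i+k$. By Lemma~\ref{lem:digits}, $dU/dt\ne0$.

\begin{lemma}\label{lem:orders}
Let $x_0,\dots,x_l$ lie in one disc, with $v(T(x_d))=p^{-d}\nu$ and $\nu>0$, and let $\max|c_d|=1$. Let $E\subset\overline\FF_p(t)$ be a finite-dimensional space whose non-zero elements satisfy $\nu\,|\ord_TU|\le10^{-2}$. If $\sum_dc_dU(x_d)=O(p^{1/25})$ for all $U$ in a basis of $E$, then $\dim E\le l$.
\end{lemma}

\begin{proof}
The estimate holds for all $U\in E$. If $U$ has order $e$, the terms of the sum have valuations $v(c_d)+ep^{-d}\nu$. Their minimum is at most $10^{-2}$, so it is attained twice. The minimum of $l+1$ affine functions of $e$ with distinct slopes has at most $l$ corners. But the elements of $E$ have $\dim E$ distinct orders.
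\end{proof}

\begin{proposition}\label{prop:indep}
Regard $z=(z_0,\dots,z_l)$ as a function of $s$ on a segment.
\begin{enumerate}
\item Let $s_0$ be off the walls, and let $P$ be a rational function over $\bC$ which is defined and has non-zero differential at $z(s_0)$. Then $P(z(s))$ is discontinuous at all walls near $s_0$, except for walls of at most $l$ levels.
\item The functions $z_0,\dots,z_l$ are algebraically independent over $\bC$.
\item Each fibre of $z_d$ has Lebesgue measure zero.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $c_d$ be the partial derivatives of $P$ at $z(s_0)$, scaled so that $\max|c_d|=1$. If $P(z)$ is continuous at a wall of level $i$ close to $s_0$, Taylor's formula and \eqref{eq:jump} give $\sum c_dU(x_{d,n+i})=O(p^{1/25})$. Suppose that this happens at levels $i_0<\dots<i_l$, with functions $U_0,\dots,U_l$. Then the functions $U_j^{p^{i_j-i_0}}$ satisfy the same estimate at the points $x_{d,n+i_0}$.

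A non-trivial linear combination of them is the $p^{i_j-i_0}$-th power of a function $cU_j+V^p$ with $c\ne0$. The derivative of that function is $c\,dU_j/dt\ne0$. So the combination is non-zero, and the absolute value of its order is at most $p^{-i_0}$ times a constant depending on $p$. Since $\nu\le2\epsilon p^{i_0}$, this contradicts Lemma~\ref{lem:orders}.

(2) Take a non-zero polynomial of least degree vanishing on some subsegment. Its differential is non-zero at some point of that subsegment off the walls, contradicting (1).

(3) For infinitely many $i<0$, the real part of $2p^{-i}\ba$ lies in $[1/3,2/3]$. The walls of level at least $i$ then cut the segment into intervals of length between $p^i/3$ and $2p^i/3$. By \eqref{eq:jump}, a fibre cannot meet both intervals adjacent to a wall of level $i$. So it has no point of density.
\end{proof}

By Proposition~\ref{prop:inv}(1),
\begin{equation}\label{eq:outer}
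\Lambda_d=\Bigl[\bM_d\,G_d\binom1{z_{d,n}}\Bigr].
\end{equation}
Here $\bM_d=\bM(T(x_{d,n}))$, formed with a fixed representative of $\sigma$ modulo $\Z$, is independent of $\beta$. The matrix $G_d$ converges to an invertible matrix which depends continuously on $(a_0,b_0)$. This limit is constant on a segment.

\begin{lemma}\label{lem:cr}
The cross-ratio of $\Lambda_0,\dots,\Lambda_3$ equals $\kappa_0+\kappa_1R(z_{0,n},\dots,z_{3,n})$, where $\kappa_0$ and $\kappa_1\ne0$ are independent of $\beta$, and $R$ converges to a rational function which depends on each of its four variables.
\end{lemma}

\begin{proof}
This is clear if the $\bM_d$ and their inverses are bounded. Otherwise $t$ is in the disc of $0$ and $L_d=\log T(x_{d,n})$ is unbounded. The affine coordinate of $\Lambda_d$ is then $L_d+y_d$, where $y_d$ converges to a M\"obius function of $z_d$. Since $|L_d|=p^d|L_0|$, all differences of the $L_d$ are comparable to $L_0$. So all first derivatives of the cross-ratio at $(L_d)$ are comparable to $L_0^{-1}$, and the higher terms are bounded by a constant times $L_0^{-2}$. With $\kappa_1=L_0^{-1}$, the limit of $R$ is a linear form in the $y_d$ with non-zero coefficients.
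\end{proof}

We keep the name $R$ for the limit. A point $\bb$ off the walls is \emph{regular} if $R$ is defined at $z$ and its four partial derivatives there are non-zero. Near such a point the convergence in the lemma is uniform. By continuity and Proposition~\ref{prop:indep}(2), regular points are open and dense among the points off the walls, both in $\Sol$ and in each segment.

\begin{proposition}\label{prop:mixed}
If $t$ is outer and $t'$ is inner, then \eqref{eq:R} fails for some conjugate.
\end{proposition}

\begin{proof}
Use the windows $n$ and $0$. By \eqref{eq:inner} and \eqref{eq:outer}, relation \eqref{eq:R} is the vanishing of a non-zero multilinear form, independent of $\beta$, in the vectors $G_d\binom1{z_{d,n}}$ and $g_d(\gamma^dt')$. Scale it so that its largest coefficient is $1$, and let $Q\ne0$ be its limit.

Fix $\mathbf n$, lift the corresponding point of \S\ref{sec:inner} to $\Gamma_\beta$, and move it slightly along the real line. The last four arguments of $Q$ stay fixed, so by Proposition~\ref{prop:indep}(2) the form vanishes identically in the first four. As this holds for all $\mathbf n$, Lemma~\ref{lem:inner} gives $Q=0$.
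\end{proof}

\subsection{Two outer specializations}

\begin{proposition}\label{prop:outer}
Two distinct outer specializations do not satisfy the hypothesis of Theorem~\ref{thm:B}(2).
\end{proposition}

We assume that $t\ne t'$ do satisfy it, and first prove two lemmas. Let $n,n'$ be windows adapted to $t,t'$. Primes mark the objects attached to $t'$.

\begin{lemma}\label{lem:shift}
There is an integer $m$, with $m-(n'-n)$ bounded, such that $p^m\equiv\pm1$ modulo each finite $e_i$.
\end{lemma}

\begin{proof}
Move along a line $(\bb+s,\bb'+ws)$ in $\Gamma_\beta$, near a point which is regular on both sides. The two cross-ratios agree, and neither $R(z)$ nor $R'(z')$ is constant. Hence
\begin{equation}\label{eq:RR}
R(z)=c+c'R'(z'),\qquad c\in\bC,\quad c'\in\bC^\times.
\end{equation}
By Proposition~\ref{prop:indep}(1), every nearby wall of $a$ of sufficiently negative level is a wall of $a'$ or of $b'$. In terms of real parts, these solutions of $a+s\in\Z[1/p]$ satisfy
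\[
a'+ws\in\Z[1/p]\qquad\text{or}\qquad b'-ws\in\Z[1/p].
\]
As $a'+b'$ is irrational, it is always the same alternative. Comparing two walls at distance $p^i$ gives $w\in\Z[1/p]$. By symmetry $w^{-1}\in\Z[1/p]$, so $w=\pm p^e$. In particular $w\ne2$, so $\Gamma_\beta\ne\Sol^2$ and $p^{n-n'}\equiv\pm p^e\pmod{e_\infty}$.

Furthermore, modulo $\Q$ the real parts satisfy $\bb'\equiv w\bb$, and either $wa\equiv a'$ or $wa\equiv-b'$. Hence $\ba'\equiv\pm w\ba$. By genericity, $p^{n-n'}\equiv\pm p^e\pmod{e_1}$. So $m=n'-n+e$ works for $e_1$ and $e_\infty$.

If $e_0$ is finite, $t$ and $t'$ avoid the discs of $0$ and $\infty$, and we may repeat the argument after $t\mapsto1/t$. This gives an integer $\tilde m$ which works for $e_1$ and $e_0$. Since $m-\tilde m$ is bounded and $p^{m-\tilde m}\equiv\pm1\pmod{e_1}$, we have $m=\tilde m$.
\end{proof}

Exchanging $t$ and $t'$ if necessary, we assume $m\ge0$. We apply Proposition~\ref{prop:inv}(2) with $h=p^m$, so that $h\mu=\mu^{(-m)}$. Both configurations are then computed along the \emph{same} sequence $\mu^{(k)}$, with the lines of $t'$ starting at the positions $d-m$. Accordingly we now put
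\[
x'_{d,k}=\phi^{k+m-d}(\gamma^dt'),\qquad z'_{d,d-m}=0.
\]
After lowering $n$ by a bounded amount, the single window $n$ is adapted to both sides. We make the choices of \S\ref{sec:limits} anew for this window. Relation \eqref{eq:RR} holds again, on every segment.

\begin{lemma}\label{lem:close}
For all fixed $d$ and $i\le0$, the points $x_{d,n+i}$ and $x'_{d,n+i}$ have the same limit.
\end{lemma}

\begin{proof}
Let $\mathcal X_i$ be the family of the eight points $x_{d,n+i},x'_{d,n+i}$ with $0\le d\le3$. They have at most two residues. So there is $D\in\{2,3,4,5\}$ such that $2+(D-1)(x+\tilde x)$ is a unit for all $x,\tilde x\in\mathcal X_i$. The same $D$ works for all $i$, since changing $i$ applies a power of Frobenius to the residues. The polynomial $\Psi=(1+(D-1)t)^2$ then satisfies
\[
v(\Psi(x)-\Psi(\tilde x))=v(x-\tilde x)\qquad(x,\tilde x\in\mathcal X_i).
\]
By Lemma~\ref{lem:digits}, replacing the digits $(D-1,1)$ by $(D,0)$ multiplies $u$ by $\Psi$, up to a constant.

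Let $s_0$ be regular on both sides. There are arbitrarily negative $i$ such that the digits of $2\ba$ at $i,\dots,i+9$ all equal $D$. For $I\subseteq\{3,\dots,9\}$ consider the wall of level $i$ at which $a$ has the following digits: those of $s_0$ above $i+9$, the digit $D$ at $i+k$ for $k\in I$, the digit $D-1$ at the other places from $i$ to $i+9$, and zeros below. The digits of $b$ from $i$ to $i+9$ are then $0$ or $1$ accordingly, and its other digits do not depend on $I$. So $J$ does not depend on $I$.

These walls are close to $s_0$. Comparing the jumps of the two sides of \eqref{eq:RR} by means of \eqref{eq:jump}, we get
\[
\sum_{x\in\mathcal X_i}c_x\prod_{k\in I}\Psi(x)^{p^k}=O(p^{1/25}),
\]
where the $c_x$ are independent of $I$ and $\max|c_x|=1$. Choose $x$ with $|c_x|=1$, and call the other seven points $\tilde x_3,\dots,\tilde x_9$. A linear combination of the relations gives
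\[
\prod_{k=3}^9\bigl(\Psi(x)^{p^k}-\Psi(\tilde x_k)^{p^k}\bigr)=O(p^{1/25}).
\]
So $v(x-\tilde x_k)\ge p^{-10}$ for some $k$.

For two points on the same side this valuation tends to $0$ as $i\to-\infty$. Hence there are $d,d'$ with $v(x_{d,n+i}-x'_{d',n+i})\ge p^{-10}$ for infinitely many $i<0$. Iterating $\phi$ shows that these two points have the same limit for every $i$. Since $\gamma x_{d,k}=x_{d+1,k+1}$, the same holds for the indices $d+l$ and $d'+l$ whenever both are non-negative. Thus $z_{d+l}=z'_{d'+l}$.

If $d\ne d'$, then \eqref{eq:RR} becomes an algebraic relation among the $z_j$ alone, or among the $z'_j$ alone. It is non-trivial because $R$ and $R'$ depend on all their variables. This contradicts Proposition~\ref{prop:indep}(2), so $d=d'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:outer}]
Let $n_0\ge0$ be the least position with $v(x_{0,n_0}-x'_{0,n_0})\ge1/10$, and put $k_0=n_0+3$. By Lemma~\ref{lem:close}, $n-n_0\to\infty$, so $v(T(x_{0,k_0}))\to0$. We make the choices of \S\ref{sec:limits} for the windows $n_0$ and $n$.

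\emph{The difference of the two lines.} Let $k\ge n_0+d$ be hyperbolic. Then $v(x_{d,k}-x'_{d,k})\ge1/10>1/(p-1)$, so Taylor's series transports the line $z'_{d,k}$ to the point $x_{d,k}$. Write its coordinate there as $z_{d,k}+\delta_{d,k}$. Transport commutes with Frobenius, so \eqref{eq:contract} gives
\begin{equation}\label{eq:delta}
\delta_{d,n}\approx p^H\,\Pi(x_{d,k_0})\,\delta_{d,k_0},\qquad\Pi=\prod_ku_k^{p^{k-k_0}}.
\end{equation}
The product runs over the $H$ hyperbolic positions $k_0\le k<n$, and $u_k$ is the function $u$ of the step starting at $k$. In particular $\delta_{d,n}\to0$.

The lines of $t'$ are given by \eqref{eq:outer} with $z_{d,n}+\delta_{d,n}$ in place of $z_{d,n}$. On the disc of $1$ the branches of $T^{1/N}$ may differ by a root of unity, but this root is independent of $d$ and does not affect the cross-ratio. So, before taking limits,
\begin{equation}\label{eq:same}
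R(z_{0,n}+\delta_{0,n},\dots,z_{3,n}+\delta_{3,n})=R(z_{0,n},\dots,z_{3,n}).
\end{equation}

\emph{The difference at the first window.} If $m=n_0=0$, then $\delta_{d,d}\approx\gamma^d(t'-t)\ne0$. So each $\delta_{d,k_0}$ is non-zero, and it is determined up to $\approx$ by finitely many digits.

In the other cases the limits of the $\delta_{d,k_0}$ are continuous functions of the digits at the window $n_0$. We claim that $\lim\delta_{0,k_0}$ is not identically zero. By \eqref{eq:contract} it is enough to show that $\lim\delta_{0,n_0}$ jumps at a wall of level $-1$.

If $n_0=0<m$, then $z_{0,0}=0$ is fixed, while $z'_{0,0}$ jumps by $pJ(x'_{0,-1})+O(p^{3/2})$. The claim follows.

If $n_0>0$, let $x,x'$ be the two points with $d=0$ at position $n_0-1$, and put $\nu_0=v(x-x')$. Then $1/(10p)\le\nu_0<1/10$. The two lines jump by $pJ(x)$ and $pJ(x')$, up to $O(p^{3/2})$. The transport at position $n_0$ multiplies the second jump by $1+O(p^{9\nu_0})$, because the points there differ by $O(p^{10\nu_0})$. Since $dJ/dt\ne0$ and $v(T(x))\to0$, the valuation of $J(x')-J(x)$ tends to $\lim\nu_0$. So the jump of $\lim\delta_{0,n_0}$ has valuation $1+\lim\nu_0$, which proves the claim.

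\emph{A linear relation.} The projections of $\Gamma_\beta$ are open. So there is a point of $\Gamma_\beta$, off all walls, which is regular at the window $n$ and at which, unless $m=n_0=0$, we have $\lim\delta_{0,k_0}\ne0$. Expand \eqref{eq:same} to first order and use \eqref{eq:delta}. We obtain
\begin{equation}\label{eq:Pi}
\sum_{d=0}^3c_d\,\Pi(x_{d,k_0})=O(p^{1/25}),\qquad\max|c_d|=1,
\end{equation}
with the same coefficients $c_d$ for all $\beta$ whose limit is close to that point and off the walls.

\emph{Too many solutions.} Let $K$ be a large fixed integer. By openness again, we can prescribe the digits $A_K$ and $A_{K+1}$ at the window $n_0$, keeping the digits from $0$ to $K-1$, without leaving this neighbourhood. Given the lower digits, $A_K+B_K$ is fixed modulo $p$. The logarithmic derivative of $u/u_*$ at $t=0$ is $-(A+B+2AB)$, which is not constant on such a set of digits. So there are two values of $A_K$ for which the quotient of the functions $u$ is not a $p$-th power. For each of them choose two values of $A_{K+1}$ with the same property.

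We obtain four functions $\Pi_j=U_jV_j^{P}$, where $P=p^{K-1}$ and $U_j$ collects the factors up to position $n_0+K+1$. The $U_j$ do not depend on the index. They are linearly independent over $\overline\FF_p(t^P)$, as one sees by grouping a relation first according to $A_K$ and then according to $A_{K+1}$. Hence some Wronskian of the $U_j$, formed with Hasse derivatives of order less than $P$, is non-zero. These derivatives commute with multiplication by the $V_j^P$.

By Cramer's rule, any non-trivial constant combination of the $\Pi_j$ is non-zero, and its order differs by a bounded amount from the order of one of the $\Pi_j$. As $v(T(x_{0,k_0}))\to0$, Lemma~\ref{lem:orders} applies with $l=3$ to the four-dimensional span of the $\Pi_j$. This contradicts \eqref{eq:Pi}.
\end{proof}

\section{The local theorem}\label{sec:local}

One configuration is not covered by the previous sections. For it we let $\alpha$ vary as well as $\beta$.

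\begin{proposition}\label{prop:opposite}
If $t$ is in the disc of $1$ and $t'$ is in the disc of $\infty$, then \eqref{eq:R} fails for some conjugate.
\end{proposition}

\begin{proof}
The substitution $t\mapsto t/(t-1)$ exchanges the two discs and the roles of $\alpha$ and $\beta$. Let $n$ be $0$ if $t$ is inner, and an adapted window otherwise. Define $n'$ in the same way from $t'/(t'-1)$, and choose $\theta$ as in \S\ref{sec:limits}. The pairs $(\alpha_n,\beta_n)$ equidistribute in $\Sol^2$.

Let $\sigma\in(0,1)$ represent $2\alpha_n$, and put $\nu=p^nv(T(t))$. The line $\Lambda_d$ is spanned by $\bM_d\mathbf g_d$ with $\bM_d$ diagonal. The vector $\mathbf g_d$ is $G_d\binom1{z_{d,n}}$ in the outer case, and $g_d(\gamma^dt)$ in the inner case, where we now allow arbitrary digits. In the inner case the exponent in $\bM_d$ is $p^{-d}(\sigma+l)$ for a bounded integer $l$. So in both cases the affine coordinate of $\Lambda_d$ has valuation
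\begin{equation}\label{eq:val}
p^{-d}\nu\sigma+c_d,
\end{equation}
where $c_d$ is determined, up to boundedly many possibilities, by the valuations of the entries of $\mathbf g_d$.

We claim that for almost every $\ba$, each entry of $\lim\mathbf g_d$ vanishes on a set of $\bb$ of measure at most $1/20$. In the outer case this follows from Proposition~\ref{prop:indep}(3). In the inner case fix $a_d+b_d$. If the same entry vanishes for $a_d$ and $a_d+l$, then $\omega_0$ and $\omega_l$ span the same eigenline of local monodromy at the point $\lim\gamma^dt$. This point is not the centre, where $g=(1,1)$. By Lemma~\ref{lem:K} this happens for at most countably many $a_d$. So twenty consecutive translates of the vanishing set in $\Z_p$ are almost disjoint, which proves the claim.

Thus all eight entries are non-zero on a subset of $\Sol^2$ of measure at least $3/5$. For $C_1$ large, it contains a compact set of measure more than $0.58$, off the walls, on which $2\ba$ is $C_1$-Diophantine. The entries are uniformly continuous there, so their valuations are locally constant. It follows that for more than $55\%$ of the pairs $(\alpha,\beta)$, the $c_d$ belong to a set of bounded cardinality. The same holds for $t'$, so it holds on both sides for more than $10\%$ of the pairs.

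Discard the vanishing proportion of pairs for which two of the valuations \eqref{eq:val} coincide, on either side. For four points with distinct valuations, the gap between the two middle valuations is the largest valuation of one of their cross-ratios. So \eqref{eq:R} says that the gap is the same for $t$ and $t'$. For $t$ it has the form $(p^{-d}-p^{-d'})\nu\sigma+c_d-c_{d'}$ with $d\ne d'$. For $t'$ it takes boundedly many values once $\beta$ is fixed. Hence each $\beta$ occurs with boundedly many $\alpha$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
(2) Take a sequence of counterexamples. If $e_0$ is finite, permute the singular points so that neither $t$ nor $t'$ is in the disc of $0$. By Proposition~\ref{prop:opposite}, they do not occupy both discs of $1$ and $\infty$. After exchanging these two discs if necessary, we are in the setting of \S\S\ref{sec:inner}--\ref{sec:outer}. Propositions~\ref{prop:inner}, \ref{prop:mixed} and~\ref{prop:outer} exclude all cases.

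(1) We normalize a sequence of counterexamples $t$ in the same way. By \eqref{eq:inner} or \eqref{eq:outer}, the product $\det(\Lambda_0,\Lambda_1)\det(\Lambda_0,\Lambda_2)\det(\Lambda_1,\Lambda_2)$ is a non-zero form of degree two in each of $\mathbf g_0,\mathbf g_1,\mathbf g_2$, with coefficients independent of $\beta$. Scale it to have a non-zero limit. By Lemma~\ref{lem:inner} or Proposition~\ref{prop:indep}(2), the three lines are distinct for some conjugate $\mu$.

An endomorphism $\eta$ commuting with $F$ preserves these lines, so it is a scalar on $D_\mu(t)$. This scalar is the image of half the trace of $\eta$ over $F$, say $c\in F$. The image of $\eta-c$ is an abelian variety with an action of $F$ whose cohomology has no $\mu$-eigenspace. It is therefore zero, and $\eta=c$.
\end{proof}

\section{Large image and linear independence}\label{sec:global}

Take $p=101$ and $C=C(101)$, and fix an embedding $\Qb\subset\Qb_p$.

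\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Faltings's theorem \cite{Fa} and Theorem~\ref{thm:B}(1), the restriction of $V_\lambda(\xi_i)$ to any open subgroup of $\Gal_L$ is semisimple with commutant $F_\lambda$. So the Zariski closure of the image on $V_\lambda(\xi_i)$ contains $\SL_2$, for every $\lambda$.

The derived Lie algebra of the joint image is thus a subalgebra of $\mathfrak{sl}_2^m$ which surjects onto each factor. If it is proper, Goursat's lemma shows that its projection to some pair of factors $i\ne j$ is the graph of an automorphism. This automorphism is conjugation by an element of $\GL_2(F_\lambda)$. The Galois image normalizes the graph, so $V_\lambda(\xi_j)$ is a twist of $V_\lambda(\xi_i)$.

The characteristic polynomials of Frobenius elements lie in $F[X]$ and do not depend on $\lambda$. Hence the adjoint representations of $V_{\lambda'}(\xi_i)$ and $V_{\lambda'}(\xi_j)$ are isomorphic for every $\lambda'$. The joint image at $\lambda'$ is then not dense in a group containing $\SL_2^2$, so by the same argument the two representations are twists of each other. Restricting to a decomposition group at $p$ and applying Theorem~\ref{thm:B}(2), we get $\xi_i=\xi_j$, a contradiction.
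\end{proof}

We use W\"ustholz's theorem in the following form. It is the description of all linear relations among periods of $1$-motives (see \cite{Wu} and \cite[Chapter 9]{HW}), applied to $\Ab\times\mathbb G_m$.

\begin{theorem}[W\"ustholz]\label{thm:W}
Let $\Ab$ be an abelian variety over $\Qb$ and let $\mathcal E=\End(\Ab)\otimes\Qb$. Integration defines an injective map
\[
H^1_{\rm dR}(\Ab)\otimes_{\mathcal E}H_1(\Ab(\mathbb C),\Qb)\to\mathbb C,
\]
and its image does not contain $\pi$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The form $\omega=x^{b-1}(1-x)^{c-b-1}(1-zx)^{-a}dx$ on Euler's curve is of the second kind, because none of its exponents is an integer. It lies in the eigenspace of an embedding $\chi\colon F\to\Qb$. Its periods span the solutions of Gauss's equation, which is irreducible and has non-vanishing Wronskian. So $\omega,\nabla\omega$ is a basis of this eigenspace in every fibre.

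Integrate over Pochhammer's contour, transported along the path which defines the branch at $\xi_i$. The periods of $\omega$ and $\nabla\omega$ over this cycle are
\[
\varrho\,B\,f(\xi_i)\quad\text{and}\quad\varrho\,B\,f'(\xi_i),\qquad B=\frac{\Gamma(b)\Gamma(c-b)}{\Gamma(c)},\quad\varrho\in\Qb^\times.
\]
They are not both zero, so the $\chi$-component of the cycle is non-zero.

If $c\in\Z$, then $B$ is a non-zero algebraic multiple of $\pi$, and we put $\mathcal B=0$. Otherwise $B$ is a period of the $\chi$-eigenspace of the new part $\mathcal B$ of the Jacobian of $y^N=x^{Nb}(1-x)^{N(c-b)}$, for a suitable action of $F$. The cohomology of $\mathcal B$ has rank one over $F$.

Let $\Ab=\mathcal B\times\prod_i\Ab_{\xi_i}$. By Theorem~\ref{thm:A} there are no non-zero $F$-linear homomorphisms between different factors, and the commutant of $F$ on each factor is $F$. Let $e\in F\otimes\Qb\subset\mathcal E$ be the idempotent of $\chi$. Then $e\mathcal Ee$ is a product of copies of $\Qb$, one for each factor. Since $\mathcal E$ is semisimple, $H^1_{\rm dR}(\Ab)e\otimes_{e\mathcal Ee}eH_1(\Ab)$ injects into $H^1_{\rm dR}(\Ab)\otimes_{\mathcal E}H_1(\Ab)$. The first space is the direct sum, over the factors of $\Ab$, of the tensor products of their $\chi$-eigenspaces.

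By Theorem~\ref{thm:W}, the numbers $B$, $Bf(\xi_i)$ and $Bf'(\xi_i)$ are therefore linearly independent over $\Qb$. Dividing by $B$ gives the result.
\end{proof}

\end{document}
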